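\documentclass[11pt,a4paper]{article}

\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\Per}{\mathcal P}
\newcommand{\diff}{\mathrm d}
\DeclareMathOperator{\ch}{ch}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Existence of symplectic structures\\ on six-manifolds with $b_2=1$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove an existence theorem for symplectic forms on closed 6-manifolds of prescribed diffeomorphism type. Let $M$ be simply connected and spin, with torsion-free homology and $H^2(M;\Z)=\Z a$. We show that if $1160\leq -p_1\cdot a\leq 7a^3$, then $a$ is represented by a symplectic form with $c_1=0$. The third Betti number is arbitrary and no stabilisation of $M$ is needed. It follows that a positive proportion of the simply connected spin manifolds with the integral homology of $\CP^3$ are symplectic, as are all but finitely many of their homotopy types with $a^3\neq0$. The proof turns a suitable basis of the K3 lattice into a chain of 23 symplectic manifolds meeting along K3 surfaces, and then smooths the chain. The method does not apply to non-spin manifolds, or when $p_1\cdot a\geq0$.
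\end{abstract}

\tableofcontents

\section{Introduction}

Let $M^{2n}$ be a closed almost complex manifold and let $a\in H^2(M;\R)$ satisfy $a^n>0$. The question of whether $M$ must then be symplectic goes back to Thurston \cite{Thurston}. In this article we answer it positively for a large class of 6-manifolds with $b_2=1$. These are the manifolds in which there is least room to manoeuvre: the symplectic class is fixed up to scale, and there are no exceptional divisors and no symplectic hypersurfaces with trivial normal bundle.

Some notation first. By a \emph{Wall manifold} we mean a closed, smooth, simply connected, oriented spin 6-manifold with torsion-free homology. Suppose that $H^2(M;\Z)=\Z a$ and that $a^3\neq0$. We fix the sign of $a$ by requiring $a^3>0$, and put
\[
d=\langle a^3,[M]\rangle,\qquad p=\langle p_1(M)\,a,[M]\rangle .
\]
Wall proved that $M$ is determined up to oriented diffeomorphism by $(d,p,b_3)$, and that the only restrictions on these numbers are that $b_3$ is even and
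\begin{equation}\label{Wall}
p\equiv 4d \pmod{24}
\end{equation}
(see \cite{Wall}). By a theorem of \v Zubr, changing $p$ by a multiple of 48 does not change the homotopy type (see \cite[\S1]{OV}). All of these manifolds have almost complex structures with $c_1=0$.

For comparison, we recall what happens in dimension four. There, Taubes' non-vanishing theorem for the Seiberg--Witten invariants prevents many almost complex manifolds with $b_+>0$ from being symplectic \cite{Taubes}. The constraint is particularly severe when $c_1=0$: Morgan and Szab\'o showed that a closed simply connected symplectic 4-manifold with $c_1=0$ is homeomorphic to a K3 surface \cite{MS}. Fine and Ghosh have extended the Seiberg--Witten equations to every dimension, in the tentative hope that similar obstructions might be found there (\cite{FG}; see also \cite{Ghosh}).

Manifolds with the homology of $\CP^3$ are a natural place to look. A K\"ahler manifold with this homology is Fano, by Riemann--Roch and Yau's inequality, and so has $d\in\{1,2,5,22\}$ \cite{IP}. Tolman found the same four values for symplectic manifolds with a Hamiltonian circle action \cite{Tolman1}. Our main result shows that without such hypotheses the picture is entirely different.

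\begin{theorem}\label{main}
Let $M$ be a Wall manifold with $b_2=1$ and
\begin{equation}\label{range}
1160\leq -p\leq 7d .
\end{equation}
Then $M$ has a symplectic form $\omega$ with $[\omega]=a$ and $c_1(M,\omega)=0$.
\end{theorem}

\begin{corollary}\label{homotopy}
Every Wall manifold with $b_2=1$ and $d\geq172$ is homotopy equivalent to a closed symplectic manifold with $c_1=0$.
\end{corollary}

Neither statement involves $b_3$. Fix $b_3$ and count the diffeomorphism types with $0<d\leq R$ and $|p|\leq R$. The proportion which satisfy \eqref{range} tends to $13/28$ as $R\to\infty$. Taking $b_3=0$, we see that for every $d\geq172$ the ring $\Z[a,b]/(a^2-db,\,b^2)$, with $b$ of degree four, is the cohomology of a simply connected symplectic 6-manifold. Fixing $(d,p)$ instead, we see that an integral symplectic class, together with its products with $c_1$ and $c_2$, gives no bound on the Euler characteristic.

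In short: \emph{throughout the sector \eqref{range} there is no obstruction to the existence of a symplectic structure, whether from gauge theory or elsewhere.}

This is not a solution of the general existence problem, even when $b_2=1$. Our construction always has $c_1=0$ and $p<0$. It says nothing about non-spin manifolds, or about manifolds with $p\geq0$ such as $\CP^3$ itself. We have made no attempt to optimise the constants.

There are many ways to build symplectic manifolds with part of their topology prescribed. Gompf realised every finitely presented fundamental group \cite{Gompf}. With $c_1=0$ in dimension six, Smith, Thomas and Yau introduced conifold transitions \cite{STY}, whilst Fine and Panov found simply connected examples with $b_3=0$ \cite{FP1}, and then ones with $b_2$ arbitrarily large \cite{FP2}. Eliashberg and Murphy prescribe the whole manifold, but their forms have a singular point \cite{EM}. We do not know of a result in the literature which gives non-singular forms on a range of prescribed diffeomorphism types such as \eqref{range}.

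Several of our ingredients have a history. Smoothing threefolds which meet along a K3 surface is a standard source of Calabi--Yau manifolds, following Kawamata and Namikawa \cite{KN}. Hashimoto and Sano twisted the gluing to obtain non-K\"ahler complex examples \cite{HS}. The symplectic version in \S\ref{smoothing} combines Gompf's sum with a blow-up. Kovalev used the Torelli theorem and hyperk\"ahler rotation to reduce a matching problem to lattice theory \cite{Kovalev}. Closest to our approach is the work of Cho \cite{Cho} and Tolman \cite{Tolman2}, who used paths of symplectic forms on a K3 surface to construct circle actions which have no K\"ahler counterpart. What we add is the use of a broken path whose corners form a \emph{basis} of the K3 lattice. This makes all of the unwanted homology cancel, over the integers, whilst leaving enough freedom to prescribe $d$, $p$ and $b_3$ independently.

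The plan of the article is this. In \S\ref{construction} we state the construction precisely. In \S\ref{K3} we collect what is needed about K3 surfaces. In \S\ref{smoothing} we smooth a chain of symplectic 6-manifolds and compute the topology of the result. These are combined in \S\ref{assembly}. Finally, in \S\ref{bases} we solve the lattice problem and prove Theorem~\ref{main} and Corollary~\ref{homotopy}.

\subsection{Six-manifolds from bases of the K3 lattice}\label{construction}

Let $\Lambda$ be the even unimodular lattice of signature $(3,19)$, and write $\Lambda_\R=\Lambda\otimes\R$. Given a $\Z$-basis $x_0,\ldots,x_{21}$ of $\Lambda$, set
\begin{equation}\label{Cj}
C_0=5x_0-x_1,\qquad C_j=2x_j-x_{j-1}-x_{j+1}\quad(1\leq j\leq20),\qquad C_{21}=5x_{21}-x_{20}.
\end{equation}

\begin{definition}\label{admissible}
The basis is \emph{admissible} if the following hold.
\begin{enumerate}
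\item $x_0^2=x_{21}^2=4$.
\item Every point of each segment $[x_j,x_{j+1}]\subset\Lambda_\R$ has positive square.
\item For every $j$, $x_j\cdot C_j>0$ and $C_j^2\geq-2$.
\end{enumerate}
\end{definition}

\begin{theorem}\label{basis-to-manifold}
For every admissible basis there is a Wall manifold with $b_2=1$, carrying a symplectic form in the class $a$ with $c_1=0$, whose invariants are
\begin{align}
d&=2+\sum_{j=0}^{20}\left(x_j^2+x_j\cdot x_{j+1}+x_{j+1}^2\right),\label{d}\\
p&=-1032-2\sum_{j=0}^{21}x_j\cdot C_j,\label{p}\\
b_3&=\sum_{j=0}^{21}\left(C_j^2+2\right).\label{b3}
\end{align}
\end{theorem}

The manifold is obtained from a chain with a copy of $\CP^3$ at each end and 21 sphere bundles over the K3 surface in between. Neighbours meet along a K3 surface with symplectic class $x_j$, and $C_j$ is the sum of the first Chern classes of its two normal bundles.

Notice that conditions 1--3 and the formulae \eqref{d}--\eqref{b3} only involve the products $x_i\cdot x_j$ with $|i-j|\leq2$. The other entries of the Gram matrix are at our disposal, and we will use them to make the $x_j$ into a basis of $\Lambda$.

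\section{Symplectic K3 surfaces}\label{K3}

A \emph{marking} of a K3 surface $X$ is an isometry $H^2(X;\Z)\cong\Lambda$. A \emph{root} is a vector in $\Lambda$ of square $-2$. The positive definite 3-planes in $\Lambda_\R$ form a contractible space, and so we can orient them all coherently. Let $\Per$ be the set of pairs $(x,\Pi)$, where $x\in\Lambda_\R$ has $x^2>0$ and $\Pi\subset x^\perp$ is a positive definite 2-plane. We orient $\Pi$ so that $\R x\oplus\Pi$ has the chosen orientation. The projection $(x,\Pi)\mapsto x$ is a fibre bundle with contractible fibres. Let $\Per^0\subset\Per$ be the open set where no root is orthogonal to $\R x\oplus\Pi$.

We use the Torelli theorem and the surjectivity of the period map \cite[VIII, \S\S11--14]{BHPV}, together with Yau's theorem \cite{Yau}, in the following form.

\begin{theorem}\label{Torelli}
For each $(x,\Pi)\in\Per^0$ there is a marked K3 surface, unique up to isomorphism, on which $x$ is a K\"ahler class and $\Pi$ is spanned, as an oriented plane, by the real and imaginary parts of a holomorphic 2-form. The class $x$ contains a unique Ricci-flat K\"ahler form, and the metric is hyperk\"ahler. The surfaces and forms make up a smooth family over $\Per^0$.
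\end{theorem}

We write $X(x,\Pi)$ for the resulting marked symplectic 4-manifold. When $x\in\Lambda$, we call $\Pi$ \emph{generic} if no non-zero vector of $\Lambda$ is orthogonal to $\R x\oplus\Pi$. This excludes only countably many submanifolds of codimension two, so generic planes exist.

\begin{lemma}\label{surfaces}
Let $x\in\Lambda$ have $x^2>0$ and let $\Pi$ be generic.
\begin{enumerate}
\item If $C\in\Lambda$ is primitive, with $x\cdot C>0$ and $C^2=2h-2\geq-2$, then $C$ is Poincar\'e dual to a connected embedded symplectic surface of genus $h$ in $X(x,\Pi)$.
\item If $x^2=4$, then $X(x,\Pi)$ is symplectomorphic to a smooth quartic in $\CP^3$, with the Fubini--Study form scaled so that lines have area one.
\end{enumerate}
\end{lemma}

\begin{proof}
The classes of the parallel self-dual 2-forms fill out $W=\R x\oplus\Pi$. Let $y$ be the orthogonal projection of $C$ to $W$, so that $x\cdot y=x\cdot C>0$. Let $J$ be the complex structure in the hyperk\"ahler family for which the parallel form $\omega_y$ in the class $y$ is K\"ahler. The parallel self-dual forms orthogonal to $\omega_y$ are the real parts of the $J$-holomorphic 2-forms. So $D\in\Lambda$ has type $(1,1)$ for $J$ exactly when its projection to $W$ is a multiple of $y$.

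For such a $D$, the projection of $(x\cdot C)D-(x\cdot D)C$ is a multiple of $y$ which is orthogonal to $x$, and so is zero. Since $\Pi$ is generic, $(x\cdot C)D=(x\cdot D)C$. Hence the Picard group of $J$ is $\Z C$.

As $C^2\geq-2$ and $y\cdot C>0$, Riemann--Roch shows that $C$ is effective. The class of every curve is a positive multiple of $C$, so all members of $|C|$ are reduced and irreducible. If $h=0$, such a curve has arithmetic genus zero and is smooth. If $h=1$, then $|C|$ has two distinct members, which must be disjoint, so there are no base points. If $h\geq2$, then the surface is projective and $|C|$ has no base points by \cite[Theorem~3.1]{SD}. In the last two cases Bertini's theorem gives a smooth member.

The symplectic form of $X(x,\Pi)$ is $(x\cdot y/y^2)\,\omega_y$ plus the real part of a $J$-holomorphic 2-form. It is therefore positive on every $J$-holomorphic curve. This proves the first part.

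For the second, $x$ is primitive because $\Lambda$ is even. Taking $C=x$ above shows that the Picard group of the original complex structure is $\Z x$. An ample generator of square four embeds the surface as a quartic \cite{SD}. The Ricci-flat and Fubini--Study forms are cohomologous K\"ahler forms, so Moser's theorem applies.
\end{proof}

\begin{remark}
The first part puts no upper bound on the genus in terms of the area. For a curve which is holomorphic in the original complex structure, the Hodge index theorem would give $x^2C^2\leq(x\cdot C)^2$. Escaping from this inequality is what allows $b_3$ to be arbitrary in Theorem~\ref{main}.
\end{remark}

We can now make the pieces which go in the middle of the chain.

\begin{proposition}\label{neck}
Let $(x,\Pi),(x',\Pi')\in\Per^0$, with $x,x'\in\Lambda$, and suppose that every point of $[x,x']$ has positive square. Put $e=x'-x$. There is an $S^2$-bundle $\pi\colon Y\to X$ over a marked K3 surface, with a symplectic form $\Omega$ and disjoint symplectic sections $S,S'$, such that the following hold.
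\begin{enumerate}
\item As marked symplectic manifolds, $S\cong X(x,\Pi)$ and $S'\cong X(x',\Pi')$.
\item $[\Omega]=\pi^*x+[S']$. The normal bundles of $S$ and $S'$ have first Chern classes $-e$ and $e$.
\item $c_1(Y)=[S]+[S']$, and
\[
\int_Y\Omega^3=x^2+x\cdot x'+x'^2,\qquad \int_Yp_1(Y)\,[\Omega]=e^2-48 .
\]
\end{enumerate}
\end{proposition}

\begin{proof}
Lift the path $x+te$, $t\in[0,1]$, to a smooth path in $\Per$ with the given end points. In the part of $\Per$ lying over this segment, the points orthogonal to a given root have codimension at least two. After a perturbation fixing the ends, the lift lies in $\Per^0$. Trivialising the family of Theorem~\ref{Torelli} along the lift gives symplectic forms $\omega_t$ on a fixed marked manifold $X$, with $[\omega_t]=x+te$.

Since $[\dot\omega_t]=e$ is integral, there is a principal $\R/\Z$-bundle $P\to X$ with a smooth family of connection forms $\alpha_t$ satisfying $\diff\alpha_t=\dot\omega_t$. On $P\times[0,1]$, the form
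\[
\Omega=\omega_t+\diff t\wedge\alpha_t
\]
is closed, and $\Omega^3=3\,\omega_t^2\wedge\diff t\wedge\alpha_t$ is nowhere zero. Collapse the circles at $t=0$ and $t=1$, as in a symplectic cut \cite{Lerman}. This gives $(Y,\Omega)$ and the two sections. The volume is $3\int_0^1(x+te)^2\,\diff t$, as claimed.

The fibres have area one, and $[\Omega]$ restricts to $x$ on $S$ and to $x'$ on $S'$. Hence
\[
[\Omega]=\pi^*x+[S']=\pi^*x'+[S].
\]
Restricting to the sections gives their normal bundles. The tangent bundle of $Y$ is the sum of the vertical tangent bundle, which has Euler class $[S]+[S']$, and its symplectic complement, which is isomorphic to $\pi^*TX$. Now $c_1(X)=0$ and $p_1(X)=-48$. This gives $c_1(Y)$, and also
\[
\int_Yp_1(Y)[\Omega]=-48+\int_Y\left([S]^2+[S']^2\right)[\Omega]=-48-e\cdot x+e\cdot x'=e^2-48.\qedhere
\]
\end{proof}

\section{Smoothing a chain}\label{smoothing}

In this section we work in the following setting. Let $Y_0,\ldots,Y_{n+1}$ be closed simply connected symplectic 6-manifolds. For $0\leq j\leq n$, let $V_j$ be a closed simply connected symplectic 4-manifold, embedded symplectically in both $Y_j$ and $Y_{j+1}$, with normal bundles $N_j^-$ and $N_j^+$ respectively. We assume that $V_{j-1}$ and $V_j$ are disjoint in $Y_j$, and that
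\[
c_1(N_j^-)+c_1(N_j^+)
\]
is Poincar\'e dual to a non-empty connected symplectic surface $\Sigma_j\subset V_j$. Let $M_0$ be the union of the $Y_j$, glued along the $V_j$.

\subsection{The symplectic form}

\begin{proposition}\label{smooth}
There is a closed connected symplectic 6-manifold $M$ and a continuous map $\kappa\colon M\to M_0$ with the following properties. Away from the $V_j$, it is an orientation-preserving homeomorphism. Over $V_j\setminus\Sigma_j$ it is an oriented circle bundle, and over $\Sigma_j$ its fibres are points.
\end{proposition}

\begin{proof}
The construction takes place near each $V_j$ separately, so we drop the index. Choose a compatible almost complex structure on $(V,\omega_V)$ which preserves $T\Sigma$. Choose Hermitian metrics and unitary connections on $N^\pm$. Together these give an almost complex structure $J$ on the total space $E$ of $N^-\oplus N^+$. We write $u,v$ for the tautological sections of the pull-backs of $N^-,N^+$. Their covariant derivatives are complex linear.

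Let $\theta^\pm$ be the angular forms of the connections, and set
\[
\Omega=\omega_V+\tfrac12\,\diff\left(|u|^2\theta^-+|v|^2\theta^+\right).
\]
Fix $r>0$ so small that $\Omega$ tames $J$ on $D=\{|u|^2+|v|^2\leq r^2\}$. By the symplectic neighbourhood theorem, after decreasing $r$ we can identify $D\cap\{uv=0\}$ symplectically with a neighbourhood of $V$ in $M_0$. We take these neighbourhoods to be disjoint for different $j$.

The bundle $L=N^-\otimes N^+$ has a section $s$ which vanishes transversely along $\Sigma$ and nowhere else, and whose derivative along $\Sigma$ is complex linear. Thus $\bar\partial s$ vanishes on $\Sigma$, and so $|\bar\partial s|\leq K|s|$ for some constant $K$. Let $\psi$ be a smooth non-increasing function of $\rho=|u|^2+|v|^2$, equal to $1$ for $\rho\leq r^2/4$ and to $0$ for $\rho\geq r^2/2$. For $\delta>0$, put
\[
f=uv-\delta\psi s,\qquad Z=\{f=0\}\subset D .
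\]

We claim that on $Z$ we have $\partial f\neq0$ and $|\bar\partial f|/|\partial f|=O(\sqrt\delta)$. In the region $\rho\geq r^2/4$ this holds because $|\partial f|\geq r/2-O(\delta)$ and $|\bar\partial f|=O(\delta)$. In the region $\rho\leq r^2/4$, the equation of $Z$ gives $|u||v|=\delta|s|$, and
\[
|\partial f|^2=|u|^2+|v|^2+\delta^2|\partial s|^2,\qquad
|\bar\partial f|=\delta|\bar\partial s|\leq K|u||v| .
\]
If $u=v=0$ then $s=0$, and so $\partial s\neq0$. Thus $\partial f$ never vanishes, and
\[
\frac{|\bar\partial f|}{|\partial f|}\leq K\min(|u|,|v|)\leq K\sqrt{\delta|s|},
\]
which proves the claim.

As in \cite{Donaldson}, it follows that for small $\delta$ the set $Z$ is a smooth submanifold whose tangent spaces are uniformly close to complex subspaces. Since $\Omega$ tames $J$ on the compact set $D$, the submanifold $Z$ is symplectic. It agrees with $\{uv=0\}$ where $\rho\geq r^2/2$. Replacing $D\cap\{uv=0\}$ by $Z$, for each $j$, gives $M$.

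To define $\kappa$, retract $D$ onto $D\cap\{uv=0\}$ by
\begin{equation}\label{retraction}
(u,v)\longmapsto\left(\sqrt{|u|^2-|v|^2}\,\frac{u}{|u|},\,0\right)\quad\text{when }|u|>|v|,
\end{equation}
by the symmetric formula when $|v|>|u|$, and by projection to $V$ when $|u|=|v|$. Restrict this to $Z$ and extend it by the identity. Fix a point of $V$ and a value $\mu=|u|^2-|v|^2\geq0$. On $Z$ we have
\[
|v|\sqrt{\mu+|v|^2}=\delta\,\psi(\mu+2|v|^2)\,|s| .
\]
The left-hand side increases strictly from zero with $|v|$ and the right-hand side is non-increasing, so there is exactly one solution $|v|$. If $\mu>0$, the point of $Z$ is then determined by $u/|u|$. If $\mu=0$, we obtain an orbit of the circle action $(e^{i\theta}u,e^{-i\theta}v)$, which is a point precisely when $s=0$. The case $\mu<0$ is symmetric.
\end{proof}

\subsection{Topology}

\begin{lemma}\label{topology}
The manifold $M$ is simply connected, and
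\[
\chi(M)=\sum\chi(Y_j)-2\sum\chi(V_j)+\sum\chi(\Sigma_j).
\]
For any coefficient ring, $\kappa^*\colon H^2(M_0)\to H^2(M)$ is an isomorphism. Moreover, $H^2(M_0)$ is the group of tuples in $\bigoplus H^2(Y_j)$ whose restrictions agree on each $V_j$.
\end{lemma}

\begin{proof}
Removing the surfaces $\kappa^{-1}(\Sigma_j)$ does not change $\pi_1(M)$. What remains is divided by the connected hypersurfaces $\kappa^{-1}(V_j\setminus\Sigma_j)$ into a chain of pieces, whose interiors are the complements of the divisors in the $Y_j$. The fundamental group of each piece is normally generated by meridians of the divisors. By van Kampen's theorem, so is $\pi_1(M)$. But a meridian is freely homotopic to a circle fibre of $\kappa$, which shrinks to a point as it is moved to $\Sigma_j$.

The formula for $\chi(M)$ follows from additivity of the compactly supported Euler characteristic, since the circle bundles contribute zero.

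Next we apply the Leray spectral sequence to $\kappa$. The direct image of the constant sheaf is constant. The only non-zero higher direct image is the first, which is the constant sheaf on $\bigcup(V_j\setminus\Sigma_j)$ extended by zero. Its cohomology is $\bigoplus H^*(V_j,\Sigma_j)$. This vanishes in degrees 0 and 1, because $V_j$ is simply connected and $\Sigma_j$ is non-empty and connected. Hence $\kappa^*$ is an isomorphism in degree two. The last assertion follows from the Mayer--Vietoris sequence and $H^1(V_j)=0$.
\end{proof}

\subsection{Characteristic classes}

\begin{lemma}\label{classes}
Under the isomorphism of Lemma~\ref{topology}, the rational class $c_1(M)$ corresponds to the tuple $c_1(Y_j)-[V_{j-1}]-[V_j]$, where $V_{-1}$ and $V_{n+1}$ are empty. If $a\in H^2(M;\Q)$ corresponds to the tuple $(a_j)$, then
\[
\int_Ma^3=\sum\int_{Y_j}a_j^3,\qquad
\int_Mp_1(M)\,a=\sum\int_{Y_j}p_1(Y_j)\,a_j-3\sum\int_{\Sigma_j}a_j .
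\]
\end{lemma}

\begin{proof}
Since $\kappa_*[M]=\sum[Y_j]$, the formula for $a^3$ is immediate. For the others, let $\widehat M$ be the union of $M_0$ and the disc bundles $D$. It contains $M$ and deformation retracts onto $M_0$ by \eqref{retraction}. We will extend the stable tangent bundle of $M$ over $\widehat M$.

On each $V$, choose a complex bundle $F$ and a trivialisation $L\oplus F\cong\C^m$, with the same $m$ for every $j$. Over $N^-\setminus V$, multiplication by $u$ identifies $N^+$ with $L$, and so
\[
TE\oplus F=TN^-\oplus N^+\oplus F\cong TN^-\oplus\C^m .
\]
There is a similar isomorphism over $N^+\setminus V$. Using them along $\rho=r^2$, we glue $TE\oplus F$ on each $D$ to $TY_j\oplus\C^m$ on the rest of $\widehat M$. Call the resulting bundle $T$.

Along $Z$, the derivative of $f$ identifies the normal bundle with $L$. Where $\psi=0$, this is the identification just used. Hence $T|_M\cong TM\oplus\C^m$. This holds for the complex structures too, because $TZ$ is close to the complex bundle $\ker\partial f$. It follows that the characteristic classes of $M$ are pulled back by $\kappa$ from those of $T|_{M_0}$.

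Now restrict $T$ to a component $Y$, and consider a divisor $i\colon V\to Y$ with normal bundle $N^-$. Write $\nu^\pm=c_1(N^\pm)$. The contribution of $V$ to $T|_Y-TY-\C^m$ in K-theory is the difference class of the map $u\colon N^+\to N^+\otimes N^-$ on the normal disc bundle. Its Chern character is
\[
-i_*\left(e^{\nu^+}\,\frac{e^{\nu^-}-1}{\nu^-}\right)=-[V]-i_*\left(\nu^++\tfrac12\nu^-\right)-\cdots .
\]
The first term gives the formula for $c_1$. For the last formula we use $p_1=2\ch_2$. The two sides of $V$ together contribute
\[
-\int_V(2\nu^++\nu^-)\,a-\int_V(2\nu^-+\nu^+)\,a=-3\int_\Sigma a.\qedhere
\]
\end{proof}

\begin{remark}
As a check, take a hyperplane and a quartic in $\CP^4$, whose union smooths to the quintic. Here $\Sigma$ has degree 20, and the lemma gives $p=4-44-60=-100$, which is the correct value.
\end{remark}

\section{The manifold of an admissible basis}\label{assembly}

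\begin{proof}[Proof of Theorem~\ref{basis-to-manifold}]
For each $j$, choose a generic plane $\Pi_j\subset x_j^\perp$ and set $V_j=X(x_j,\Pi_j)$. By Lemma~\ref{surfaces}, $V_0$ and $V_{21}$ embed as quartics in $Y_0=\CP^3$ and $Y_{22}=\CP^3$. Their normal bundles have first Chern classes $4x_0$ and $4x_{21}$. For $1\leq j\leq21$, let $Y_j$ be the sphere bundle of Proposition~\ref{neck} with sections $V_{j-1}$ and $V_j$, and write $e_j=x_j-x_{j-1}$.

The first Chern classes of the two normal bundles of $V_j$ add up to the class $C_j$ of \eqref{Cj}. This class is primitive, since one of its coordinates in our basis is $-1$. By Lemma~\ref{surfaces} it is represented by a connected symplectic surface $\Sigma_j$, with $\chi(\Sigma_j)=-C_j^2$. We are therefore in the setting of \S\ref{smoothing}, and obtain a closed simply connected symplectic manifold $M$.

We compute $H^2(M;R)$, where $R$ is $\Z$ or a field. A class on $Y_0$ restricts to $m_0x_0$ on $V_0$, and a class on $Y_{22}$ restricts to $m_{22}x_{21}$ on $V_{21}$, where $m_0,m_{22}\in R$ are the degrees. On any other $Y_j$, a class is specified freely by its restriction to $V_{j-1}$ and its degree $m_j$ on the fibre. The restriction to $V_j$ is then obtained by adding $m_je_j$. By Lemma~\ref{topology}, $H^2(M;R)$ is the set of $(m_0,\ldots,m_{22})\in R^{23}$ for which
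\[
0=m_0x_0+\sum_{j=1}^{21}m_je_j-m_{22}x_{21}=\sum_{j=0}^{21}(m_j-m_{j+1})\,x_j
\]
in $\Lambda\otimes R$. Since the $x_j$ are a basis, this says that all the $m_j$ are equal.

So $H^2(M;R)\cong R$ for every such $R$. By universal coefficients $H_2(M;\Z)\cong\Z$, and then by Poincar\'e duality all the homology is torsion-free. The generator $a$ with every $m_j=1$ corresponds to the tuple of symplectic classes of the $Y_j$.

In each $Y_j$ the divisors add up to $c_1(Y_j)$. So $c_1(M)=0$ by Lemma~\ref{classes}, and in particular $M$ is spin. The same lemma and Proposition~\ref{neck} give \eqref{d}. This number is a sum of volumes and so is positive. Hence the symplectic class of $M$ is a positive multiple of $a$, and we rescale to make it equal to $a$.

For $p$, put $A=\sum x_j\cdot C_j$. Summing by parts,
\[
A=4x_0^2+4x_{21}^2+\sum_{j=1}^{21}e_j^2=32+\sum_{j=1}^{21}e_j^2 .
\]
Each $\CP^3$ contributes $4$ to $p$, and so
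\[
p=8+\sum_{j=1}^{21}(e_j^2-48)-3A=-1032-2A .
\]
Finally,
\[
\chi(M)=2\cdot4+21\cdot48-2\cdot22\cdot24-\sum C_j^2=4-\sum(C_j^2+2).
\]
Since $\chi(M)=4-b_3$, this is \eqref{b3}.
\end{proof}

\section{Existence of admissible bases}\label{bases}

\subsection{Completing a Gram matrix}

We need two results of Nikulin \cite[Theorem~1.12.4 and Corollary~1.13.5]{Nikulin}. Let $S$ be a non-degenerate even lattice of signature $(t_+,t_-)$.
\begin{enumerate}
\item[(N1)] If $t_+\leq3$ and $t_++t_-\leq11$, then $S$ embeds primitively in $\Lambda$.
\item[(N2)] If $t_+,t_-\geq1$ and the discriminant group $S^*/S$ can be generated by $t_++t_--3$ elements, then $S$ contains a copy of the unimodular hyperbolic plane $U$.
\end{enumerate}

The next result shows that, subject to mild conditions near the ends, the five central diagonals of the Gram matrix of a basis of $\Lambda$ can be prescribed.

\begin{proposition}\label{Gram}
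Let $q_0,\ldots,q_{21}$ be positive even integers, and let $r_0,\ldots,r_{20}$ and $z_1,\ldots,z_{20}$ be integers. Suppose that $q_1q_2>r_1^2$, and that for each of $i=18$ and $i=19$ the $2\times2$ minors of
\begin{equation}\label{minors}
\begin{pmatrix}r_{i-1}&q_i&r_i\\ z_i&r_i&q_{i+1}\end{pmatrix}
\end{equation}
have no common prime factor. Then $\Lambda$ has a basis $x_0,\ldots,x_{21}$ with
\[
x_j^2=q_j,\qquad x_j\cdot x_{j+1}=r_j,\qquad x_{j-1}\cdot x_{j+1}=z_j .
\]
\end{proposition}

\begin{proof}
The data prescribe the Gram matrix of $x_0,\ldots,x_3$ except for the entry $x_0\cdot x_3$. The span of $x_1,x_2$ is positive definite. If the missing entry is large enough, the orthogonal complement of this span has negative determinant, and so the rank four lattice has signature $(3,1)$. We make such a choice and embed the lattice primitively in $\Lambda$, by (N1).

Now let $4\leq j\leq21$. Suppose that $x_0,\ldots,x_{j-1}$ have the required products and are part of a basis. Let $P$ be their orthogonal complement, a primitive sublattice of rank $22-j$. It is negative definite, since it is orthogonal to a positive 3-plane. Let $B=\Z x_{j-2}\oplus\Z x_{j-1}$.

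We claim that the map $P\to\Lambda/B$ is non-zero modulo every prime $\ell$. If not, $P/\ell P$ is contained in $B/\ell B$, as subspaces of $\Lambda/\ell\Lambda$. Counting dimensions, $j$ is 20 or 21. Moreover, a non-zero element of $B/\ell B$ is orthogonal to $x_{j-3},x_{j-2},x_{j-1}$. This means that the rows of \eqref{minors}, with $i=j-2$, are dependent modulo $\ell$, contrary to hypothesis.

By the claim and the Smith normal form, some $u\in P$ has primitive image in $\Lambda/B$. Thus $x_{j-2},x_{j-1},u$ are part of a basis. Since $\Lambda$ is unimodular, there is a vector $w\in\Lambda$ with
\begin{equation}\label{linear}
w\cdot x_{j-2}=z_{j-1},\qquad w\cdot x_{j-1}=r_{j-1},\qquad w\cdot u=1 .
\end{equation}

It remains to correct $w^2$. If $B$ is non-degenerate, set $K=B\oplus\Z u$. Otherwise, $B$ is positive semi-definite with a radical of rank one. In this case adjoin to $B\oplus\Z u$ a vector which pairs non-trivially with the radical, and let $K$ be the primitive closure, which has signature $(2,2)$. In both cases $K$ is primitive and non-degenerate, of rank at most four, with at most two positive directions.

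So $K^\perp$ is indefinite, of rank at least 18. Its discriminant group is isomorphic to that of $K$ and so needs at most four generators. By (N2), $K^\perp$ contains a copy of $U$, and $\Lambda=U\oplus U^\perp$. Changing the $U$-component of $w$ does not affect \eqref{linear}. Since $U$ represents every even integer, we can arrange that $w^2=q_j$.

Set $x_j=w$. The vector $u$ pairs to one with $x_j$ and to zero with its predecessors. Hence $x_0,\ldots,x_j$ are independent modulo every prime, and so are part of a basis. This completes the induction.
\end{proof}

\subsection{Prescribing the invariants}

\begin{proposition}\label{numbers}
Let $d,p$ be integers satisfying \eqref{Wall} and \eqref{range}, and let $h\geq0$ be an integer. There is an admissible basis for which the right-hand sides of \eqref{d}, \eqref{p} and \eqref{b3} are $d$, $p$ and $2h$.
\end{proposition}

\begin{proof}
We apply Proposition~\ref{Gram} with
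\begin{gather*}
q_0=q_{21}=4,\qquad q_1=q_{20}=8,\qquad q_j=2+2k_j\quad(2\leq j\leq19),\\
r_0=r_{20}=11,\qquad r_j=1+l_j\quad(1\leq j\leq19).
\end{gather*}
The integers $k_j\geq0$ and $l_j$ will be chosen below. All of them vanish except possibly $k_4,\ldots,k_{14}$ and $l_4,\ldots,l_{13}$.

At the ends, $C_0^2=C_{21}^2=100-110+8=-2$. For $1\leq j\leq20$,
\[
C_j^2=4q_j+q_{j-1}+q_{j+1}-4(r_{j-1}+r_j)+2z_j .
\]
Since the $q_j$ are even, we can choose integers $z_j$ so that $C_{10}^2=2h-2$ and all the other $C_j^2$ equal $-2$. Then \eqref{b3} gives $2h$.

With this choice $z_{18}=-3$ and $z_{19}=-6$, so the two matrices \eqref{minors} are
\[
\begin{pmatrix}1&2&1\\-3&1&2\end{pmatrix},\qquad
\begin{pmatrix}1&2&1\\-6&1&8\end{pmatrix}.
\]
The first has 7 and 3 amongst its minors, and the second has 13 and 15. Also $q_1q_2=16>r_1^2$. So a basis with these products exists, whatever the values of $k_j$ and $l_j$.

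The numbers $x_j\cdot C_j$ are $9$ for $j=0,21$, and $4$ for $j=1,20$, whilst
\begin{equation}\label{areas}
x_j\cdot C_j=2+4k_j-l_{j-1}-l_j\qquad(2\leq j\leq19).
\end{equation}
Write $k=\sum k_j$ and $l=\sum l_j$. Then \eqref{d} and \eqref{p} become
\[
d=155+4k+l,\qquad p=-1156-8k+4l .
\]
These equations have the solution
\[
k=\frac{4d-p}{24}-74,\qquad l=d-155-4k,
\]
which is integral by \eqref{Wall}. The inequalities \eqref{range} read
\[
2k-l\geq1,\qquad 20k+11l\geq71,
\]
and together they imply $k>0$. It remains to share out $k$ and $l$ so that the numbers \eqref{areas} are positive and the second condition of Definition~\ref{admissible} holds. That condition is automatic on any segment with $r_j\geq0$.

If $l\geq0$, take $k_4=\lceil k/2\rceil$, $k_5=\lfloor k/2\rfloor$ and $l_4=l$, with the others zero. All the $r_j$ are positive. For $j=4,5$, the number \eqref{areas} is at least $2k-l\geq1$, and for the other values of $j$ it is $2$.

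If $l<0$, put $m=\lfloor k/11\rfloor$ and choose $k_4,\ldots,k_{14}\geq m$ with sum $k$. Since $-l<20k/11<20(m+1)$, we can choose $l_4,\ldots,l_{13}$ between $-2m-2$ and $0$ with sum $l$. The numbers \eqref{areas} are then all at least $2$. For $4\leq j\leq13$ we have
\[
|r_j|\leq2m+1<\min(q_j,q_{j+1}),
\]
so $x_j$ and $x_{j+1}$ span a positive definite plane. The remaining $r_j$ are positive.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $(d,p,2h)$ be the invariants of $M$. Proposition~\ref{numbers} and Theorem~\ref{basis-to-manifold} give a Wall manifold with the same invariants, carrying a symplectic form in the class of its generator with $c_1=0$. By Wall's theorem there is an orientation-preserving diffeomorphism from $M$ to this manifold, and it necessarily matches the generators of positive cube. Pull back the symplectic form.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{homotopy}]
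By \eqref{Wall}, $p$ is a multiple of four. So there is $p'\equiv p\pmod{48}$ with $1160\leq-p'\leq1204$. Since $7d\geq1204$, the Wall manifold with invariants $(d,p',b_3)$ is symplectic with $c_1=0$. By \v Zubr's theorem it is homotopy equivalent to $M$.
\end{proof}

\end{document}
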